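\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\qp}{\partial}
\newcommand{\qa}{\alpha}
\newcommand{\qb}{\beta}
\newcommand{\qg}{\gamma}
\newcommand{\qd}{\delta}
\newcommand{\no}[1]{{:}#1{:}}
\newcommand{\vard}[2]{\frac{\delta #1}{\delta #2}}

\begin{document}

\title{Classification and quantization of Hamiltonian integrable hierarchies}
\author{Claude}
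\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every diagonalizable Hamiltonian system of hydrodynamic type, and every integrable perturbation of it with non-vanishing dispersion, can be quantized in the Heisenberg vertex algebra. We also classify these perturbations, classical and quantum: each comes from copies of the KdV hierarchy by a unique deformation of $T\bar T$ type. The condition on the dispersion cannot be dropped, since the Camassa--Holm hierarchy on zero background has no quantization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many integrable hierarchies are dispersive perturbations of Hamiltonian systems of hydrodynamic type. The unperturbed systems are well understood. By a theorem of Tsarev \cite{Tsa} they are integrable when they admit Riemann invariants, and in rank $N$ they depend on $N(N-1)/2$ functions of two variables. Dubrovin proposed to classify their integrable perturbations \cite{Dub06,Dub09}. For semisimple bihamiltonian structures this was done in \cite{DLZ,CPS}. Without a second Hamiltonian structure, the problem has been treated in the first few orders of the dispersion parameter \cite{Dub06,Yang}, and classifications have been conjectured in rank one \cite{ALM,DLYZ,BR25}.

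The known general methods of quantization also start from additional data. Feigin and Frenkel \cite{FF} start from an affine Lie algebra. Buryak and Rossi \cite{BR16}, and later Blot and Rossi \cite{BlR}, start from a cohomological field theory. Wang \cite{Wang} observed that the Heisenberg vertex algebra quantizes the constant Hamiltonian structure, and he quantized the dispersionless KdV hierarchy in this framework; see also \cite{Blot}. His formulation makes sense for any hierarchy, so one can ask which hierarchies admit a quantization.

In this paper we solve both the classification and the quantization problem, in any rank, near every point where the dispersion does not vanish. We also quantize all diagonalizable dispersionless systems. No tau structure or second Hamiltonian structure is assumed. As in \cite{BR16}, coefficient functions are formal power series in the fields.

Let us fix the notation. Denote by $\cA$ the ring of formal series in $v_i^{(k)}$, where $1\leq i\leq N$ and $k\geq 0$. It is the product of the finite-dimensional spaces spanned by monomials of polynomial degree $p$ with $d$ derivatives. We omit the dispersion parameter, whose exponent is always $d$. Let $\qp$ be the $x$-derivative, and equip $\cF=\cA/\qp\cA$ with the bracket
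\begin{equation}\label{cl}
\{F,G\}=\int\sum_i\vard{F}{v_i}\,\qp\,\vard{G}{v_i}.
\end{equation}
Every Hamiltonian structure with non-degenerate hydrodynamic leading term can be brought to this form \cite{Get}. Wang's bracket, divided by $\hbar$, is a Lie bracket on $\cF[[\hbar]]$ deforming \eqref{cl}, and we denote it by the same symbol. To treat both cases together we write $\cF_R$, with $R=\C$ in the classical case and $R=\C[[\hbar]]$ in the quantum case. The part of $F\in\cF_R$ free of derivatives and of $\hbar$ is denoted by $\bar F$.

\begin{Def}
A \emph{hierarchy} is a maximal commutative $R$-submodule $\cH\subset\cF_R$ which contains, for all $i$ and all $n\geq1$, an element $H$ with
\begin{equation}\label{lead}
\bar H=\int \frac{v_i^n}{n!}+O(v^{n+1}).
\end{equation}
A classical hierarchy is \emph{dispersionless} if $H=\bar H$ for all $H\in\cH$. A \emph{quantization} of a classical hierarchy is a quantum hierarchy which reduces to it modulo $\hbar$. Two hierarchies are \emph{equivalent} if they are related by a canonical transformation $\exp\{\cdot,X\}$ with $X\in\cF_R$.
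\end{Def}

This definition covers the systems described above. Take a Hamiltonian system of hydrodynamic type with Riemann invariants and with distinct characteristic speeds at the origin. Its conserved densities $f(v)$ are in involution, and they can be prescribed freely on the $N$ coordinate lines of the Riemann invariants through the origin \cite{Tsa}. After a rotation these lines are tangent to the axes, and we obtain a dispersionless hierarchy. An integrable perturbation in the sense of Dubrovin extends these densities to commuting elements of $\cF$, so it defines a classical hierarchy.

Let $c_i$ be the coefficient of $\int(\qp v_i)^2$, at $\hbar=0$, in an element \eqref{lead} with $n=3$. It does not depend on the choice of this element (Proposition~\ref{frame}). We call $c=(c_1,\dots,c_N)$ the \emph{dispersion} of $\cH$. Our first result is the following.

\begin{Th}\label{A}
Let $\cH$ be a classical hierarchy of any rank. If $\cH$ is dispersionless, or if $c_1\cdots c_N\neq0$, then $\cH$ has a quantization. In the dispersionless case, the quantum Hamiltonians can be chosen so that $\hbar^m$ comes with exactly $2m$ derivatives.
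\end{Th}

\noindent The hypothesis cannot be removed.

\begin{Th}\label{B}
The Camassa--Holm hierarchy, with its constant Hamiltonian structure and expanded at $u=0$, has no quantization. Its cubic and quartic Hamiltonians cannot be deformed so as to commute modulo $\hbar^2$.
\end{Th}

Next we describe the classification. Let $I$ consist of $0$ and the pairs $(i,n)$ with $n\geq1$. Put $|0|=0$ and $|(i,n)|=2n$, and call $i$ the \emph{colour} of $(i,n)$. We order $I$ lexicographically, with $0$ first. Let $K=(K_\qa)_{\qa\in I}$ consist of $K_0=\int1$ and the Hamiltonians $K_{i,n}$ of $N$ uncoupled KdV hierarchies, classical or quantum, with dispersions $c_i$. A \emph{kernel} is an array $\phi=(\phi^{\qa\qb})_{\qa<\qb}$ of elements of $R$ such that
\[
\phi^{\qa\qb}=0\ \text{ if }|\qa|+|\qb|<4,\qquad \phi^{\qa\qb}|_{\hbar=0}=0\ \text{ if }|\qa|+|\qb|=4.
\]
Given commuting Hamiltonians $H_\qa=\int h_\qa$, define currents by $\{h_\qa,H_\qg\}=\qp J_{\qa\qg}$ and consider the equation
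\begin{equation}\label{flow}
\frac{dH_\qg}{dt}=\sum_{\qa<\qb}\phi^{\qa\qb}\int\big(\no{h_\qa J_{\qb\qg}}-\no{J_{\qa\qg}h_\qb}\big).
\end{equation}
We show in Sect.\,\ref{Sflow} that it has a time-one map $\Fl_\phi$ which preserves commutativity.

\begin{Th}\label{C}
Suppose that $c_1\cdots c_N\neq0$. Every classical or quantum hierarchy with dispersion $c$ is equivalent to the hierarchy spanned by $\Fl_\phi K$ for exactly one kernel $\phi$. The classical limit corresponds to setting $\hbar=0$ in $\phi$.
\end{Th}

\noindent Fixing the dispersionless limit, we obtain the answer to Dubrovin's problem.

\begin{Cor}\label{D}
Let $\cH_0$ be any dispersionless hierarchy, and let $c_1\cdots c_N\neq0$. The equivalence classes of classical hierarchies with limit $\cH_0$ and dispersion $c$ are in bijection with $N$-tuples of skew-symmetric series $\phi_i(x,y)\in\C[[x,y]]$ without terms of degree less than $3$. In particular, $\cH_0$ has integrable dispersive perturbations.
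\end{Cor}

Finally, for arbitrary dispersion the quantization problem reduces to rank one.

\begin{Th}\label{E}
Every classical or quantum hierarchy $\cH$ is equivalent to one obtained by a map $\Fl_\phi$ from $\cL_1+\dots+\cL_N$, where $\cL_i$ is a hierarchy of rank one in $v_i$, equal to the KdV hierarchy whenever $c_i\neq0$. A classical $\cH$ has a quantization if and only if every $\cL_i$ has one.
\end{Th}

The right-hand side of \eqref{flow} is borrowed from physics. It is the bilinear deformation of Smirnov and Zamolodchikov \cite{SZ}, which includes the $T\bar T$ deformation \cite{CNST}. For spin chains it appeared earlier as the bilocal and boost deformations of \cite{BBL}. The main point of our proofs is that these deformations exhaust all integrable ones. We obtain an upper bound from resonances of the linearized equation, in the spirit of \cite{ZS,SW}, and a matching lower bound from the scattering of two solitons.

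\subsection*{Organization of the paper}
In Sect.\,\ref{S2} we recall the quantum Hamiltonian structure and determine the leading terms of a hierarchy. In Sect.\,\ref{S3} we integrate \eqref{flow} and compute the infinitesimal deformations of $K$. Theorems~\ref{A}, \ref{C}, \ref{E} and Corollary~\ref{D} are proved in Sect.\,\ref{S4}, and Theorem~\ref{B} in Sect.\,\ref{S5}. Sect.\,\ref{S6} contains concluding remarks.

\section{Heisenberg vertex algebra and integrable hierarchies}\label{S2}

\subsection{Quantum Hamiltonian structure}\label{SVA}
Following \cite[Sect.\,2]{Wang}, we identify polynomials in $v_i^{(k)}$ and $\hbar$ with states of the Heisenberg vertex algebra of rank $N$, so that $\qp$ is the translation operator. We write $\no{fg}=f_{(-1)}g$ and $\{f,G\}=\hbar^{-1}G_{(0)}f$. Only the following standard facts are needed.
\begin{enumerate}
\item[(V1)] The operators $\qp$ and $\{\cdot,G\}$ commute and are derivations of the normal order product. Moreover $\int\{f,G\}=\{\int f,G\}$ and
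\[
\{\{f,F\},G\}-\{\{f,G\},F\}=\{f,\{F,G\}\}.
\]
\item[(V2)] At $\hbar=0$ we recover the usual product and the Hamiltonian vector field of $G$. The coefficient of $\hbar^m$ in $\no{fg}$ lowers the total $p$ by $2m$ and raises the total $d$ by $2m$. In $\{f,G\}$ it lowers $p$ by $2m+2$ and raises $d$ by $2m+1$. In particular, every term of a bracket contains a derivative.
\item[(V3)] The algebra is the tensor product of its $N$ colours, and $\{\cdot,\int v_i^2/2\}=\qp_i$ is the $x$-derivative acting on the colour $i$ alone.
\end{enumerate}

Assign the \emph{weight} $k+2$ to $v_i^{(k)}$ and the weight $2$ to $\hbar$. By (V2), the product preserves the weight and the bracket lowers it by $3$. Each weight space is finite-dimensional, so both operations extend to $\cA[[\hbar]]$. The \emph{leading term} of an element is its non-zero component of lowest weight. Constant and linear functionals are central, and all other monomials have weight at least $4$. Hence canonical transformations are well defined, form a group, and preserve leading terms.

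For $S\subset\{1,\dots,N\}$, let $\cF_S$ be spanned by the functionals whose monomials involve exactly the colours in $S$. By (V2) and (V3), the bracket with a functional of one colour preserves each $\cF_S$. The polynomials in one colour without constant term form a free $\C[\qp]$-module, since $\qp$ is injective on them and raises the weight. Therefore
\begin{equation}\label{free}
\cF_S\ \text{ is a free module over }\ \C[\qp_i\colon i\in S]\big/\big(\textstyle\sum_{i\in S}\qp_i\big)\qquad(S\neq\emptyset).
\end{equation}
Here, and whenever we deal with homogeneous elements, no completion is taken.

\subsection{The KdV hierarchy}
Let $N=1$ and $c\in\C$. We use the existence of pairwise commuting $K_n\in\cF[\hbar]$, $n\geq1$, of weight $2n$, whose parts without derivatives are $\int v^n/n!$, and such that
\[
K_1=\int v,\qquad K_2=\int\frac{v^2}2,\qquad K_3=\int\Big(\frac{v^3}6+c\,v_x^2\Big).
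\]
For $c=0$ these are given by \cite[Theorem 1.3]{Wang}, and $\hbar^m$ comes with $2m$ derivatives. For general $c$ they are extracted from the commuting quantum KdV Hamiltonians $\overline G_{n-2}$ of \cite{BR16}, as follows. The coefficient of $\varepsilon^{2k}\hbar^m$ in $\overline G_{n-2}$ has at most $2k+2m$ derivatives. Its polynomial degree is $n-k-2m$, by the dimension of the double ramification cycle. The terms of the bracket of \cite{BR16} with the largest number of derivatives form our bracket, up to a rescaling of $\hbar$; see \cite[Sect.\,4]{Wang}. So the terms of the $\overline G_{n-2}$ with exactly $2k+2m$ derivatives commute in our bracket, and we set $\varepsilon^2=-24c$.

In rank $N$, let $K_{i,n}$ be $K_n$ written in $v_i$ with $c=c_i$. In the classical case we put $\hbar=0$. Denote by $\cK$ the $R$-span of all $K_\qa$; infinite sums are allowed in spans. The next lemma is well known for $N=1$ and $\hbar=0$, cf. \cite{LZ}.

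\begin{Lem}\label{cent}
An element of $\cF_{\{i\}}\otimes R$ commuting with $K_{i,3}$ lies in $\cK$. An element of $\cF_R$ commuting with all $K_{i,2}$ and $K_{i,3}$ lies in $\cK$.
\end{Lem}
\begin{proof}
By \eqref{free}, an element commuting with all $K_{i,2}$ has no components with $|S|\geq2$. So it suffices to prove the first claim, for a homogeneous $F$ in rank one. By induction on the power of $\hbar$ we may assume $R=\C$. Subtracting a multiple of some $K_n$, we may assume $\bar F=0$.

If $F\neq0$, its component $F'$ with the fewest derivatives commutes with $\int v^3/6$. Put $g=\delta F'/\delta v\neq0$. The variational derivative of $\int g\,vv_x=0$ gives $Eg=0$, where
\[
E=\sum_k\big(\qp^k(vv_x)-vv^{(k+1)}\big)\frac{\qp}{\qp v^{(k)}}.
\]
We have $Ev=0$ and $Ev_x=v_x^2$. For $k\geq2$, $Ev^{(k)}$ is $(k+1)v_xv^{(k)}$ plus a polynomial in $v^{(2)},\dots,v^{(k-1)}$. Order monomials lexicographically, higher derivatives first. The largest monomial $M$ of $g$ contains a derivative, so $v_xM$ occurs in $Eg$ with non-zero coefficient. This is a contradiction.
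\end{proof}

\subsection{Frames}
For a family $\theta=(\theta_\qa)_{\qa\in I}$ in $\cF_R$, we write $\theta=O(s)$ if all terms of each $\theta_\qa$ have weight at least $|\qa|+s$. If they have weight exactly $|\qa|+s$, we say that $\theta$ has \emph{shift} $s$. A \emph{frame} is a family $H=K+O(1)$ of pairwise commuting elements.

\begin{Prop}\label{frame}
Every hierarchy is spanned by a frame, for a unique $c$, and the leading terms of its elements lie in $\cK$. Conversely, every frame spans a hierarchy.
\end{Prop}
\begin{proof}
A hierarchy $\cH$ is its own centralizer. So it is closed and contains the constant and linear functionals, which we subtract from all elements chosen below. Note that the leading terms of commuting elements commute.

An element \eqref{lead} with $n=2$ has leading term $K_{i,2}$. Hence all leading terms are sums of functionals of at most one colour. Take an element \eqref{lead} with $n=3$. It has no terms of weight $4$, and there are no functionals of one colour and weight $5$. So its leading term is
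\[
\int\Big(\frac{v_i^3}6+\sum_j c_{ij}(\qp v_j)^2+\hbar\sum_j a_jv_j^2\Big).
\]
We remove the $a_j$ using the elements with $n=2$. These leading terms commute for different $i$, so Lemma~\ref{cent} gives $c_{ij}=0$ for $i\neq j$. Thus all $K_{i,2}$ and $K_{i,3}$, with $c_i=c_{ii}$, occur as leading terms. By Lemma~\ref{cent}, all leading terms lie in $\cK$.

We construct $H_\qa$, $\qa=(i,n)$, by induction on $n$. The leading term of an element \eqref{lead} has weight at most $2n$ and has the form $\sum r_\qb K_\qb$. By \eqref{lead}, $r_\qb$ is divisible by $\hbar$ for $\qb\neq\qa$, so only $\qb=\qa$ and indices with $|\qb|<2n$ occur. We subtract $\sum_{\qb\neq\qa}r_\qb H_\qb$ and repeat until the leading term is $K_\qa$. Successive subtraction of leading terms shows that the $H_\qa$ span $\cH$.

Conversely, if $F$ commutes with a frame, its leading term lies in $\cK$ by Lemma~\ref{cent}. So $F$ lies in the span of the frame, and this span is maximal.
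\end{proof}

\section{Bilinear deformations}\label{S3}

\subsection{Construction of the flows}\label{Sflow}
We first fix the densities. Put $\sigma(\int1)=1$, and $\sigma(F)=\frac1p\sum_iv_i\,\delta F/\delta v_i$ for $F$ of polynomial degree $p\geq1$. Extend $\sigma$ linearly over $R$; then $\int\sigma(F)=F$. Let $\qp^{-1}f$ be the element without constant term whose derivative is $f-\sigma(\int f)$. For any family $H=K+O(1)$, commuting or not, set
\[
h_\qa=\sigma(H_\qa),\qquad J_{\qa\qg}=\qp^{-1}\{h_\qa,H_\qg\},
\]
and denote the right-hand side of \eqref{flow} by $\Theta_\phi(H)_\qg$.

We say that a term of $\phi^{\qa\qb}$ proportional to $\hbar^m$ has shift $|\qa|+|\qb|-4+2m$, and we use the symbol $O(s)$ for arrays accordingly. Every kernel is $O(1)$. Since $J_{\qa\qg}$ has weight at least $|\qa|+|\qg|-4$, the sum in \eqref{flow} converges, and $\phi=O(s)$ implies $\Theta_\phi(H)=O(s)$.

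\begin{Prop}\label{Pflow}
For a kernel $\phi$, equation \eqref{flow} has a unique solution with any initial value $H=K+O(1)$, polynomial in $t$ in each weight. Its time-one map $\Fl_\phi$ has the following properties.
\begin{enumerate}
\item It maps frames to frames, and its inverse is $\Fl_{-\phi}$.
\item If $H'-H=O(s)$ and $\phi'-\phi=O(s)$, with $s\geq1$, then
\begin{equation}\label{lin}
\Fl_{\phi'}H'-\Fl_\phi H=H'-H+\Theta_{\phi'-\phi}(K)+O(s+1).
\end{equation}
\item It commutes with setting $\hbar=0$ and with taking the dispersionless limit. If $\phi$ does not depend on $\hbar$, it preserves the property that $\hbar^m$ comes with $2m$ derivatives.
\end{enumerate}
\end{Prop}
\begin{proof}
The map $\Theta_\phi$ is cubic in $H$ and $\phi=O(1)$. So $H'-H=O(s)$ implies $\Theta_\phi(H')-\Theta_\phi(H)=O(s+1)$, and the equation is solved by induction on the shift. The same estimate gives \eqref{lin}. Uniqueness gives the inverse, and (3) follows from (V2).

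It remains to show that commutativity is preserved. Put $D_\qg=\{\cdot,H_\qg\}$ and $B_{\qg\qd}=\{H_\qg,H_\qd\}$. By (V1),
\begin{align}
D_\qg h_\qa&=\qp J_{\qa\qg}+\sigma(B_{\qa\qg}),\label{id1}\\
\qp(D_\qd J_{\qa\qg}-D_\qg J_{\qa\qd})&=\{h_\qa,B_{\qg\qd}\}-D_\qd\sigma(B_{\qa\qg})+D_\qg\sigma(B_{\qa\qd}).\label{id2}
\end{align}
Brackets have no constant terms. So if all $B$ vanish, then $D_\qd J_{\qa\qg}=D_\qg J_{\qa\qd}$, and the Leibniz rule gives
\begin{equation}\label{coc}
D_\qd\big(\no{h_\qa J_{\qb\qg}}-\no{J_{\qa\qg}h_\qb}\big)-D_\qg\big(\no{h_\qa J_{\qb\qd}}-\no{J_{\qa\qd}h_\qb}\big)
=\qp\big(\no{J_{\qa\qd}J_{\qb\qg}}-\no{J_{\qa\qg}J_{\qb\qd}}\big).
\end{equation}
In general \eqref{coc} holds up to terms linear in $B$, which are read off from \eqref{id1} and \eqref{id2}. Multiplying its left-hand side by $\phi^{\qa\qb}$, summing and taking $\int$, we obtain $dB_{\qg\qd}/dt$.

Suppose that every $B_{\qg\qd}(t)$ has weight at least $|\qg|+|\qd|-3+r$; this is true for $r=0$. Since $\phi=O(1)$, the derivatives $dB_{\qg\qd}/dt$ satisfy the same bound with $r+1$. If $B(0)=0$, then so does $B(t)$. By induction $B(t)=0$.
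\end{proof}

\begin{Ex}
Let $N=1$, $c=-1/24$ and $\hbar=0$. The pairs $(0,2)$ and $(1,2)$ contribute to $\Theta(K)_3$ the functionals
\[
\int\Big(\frac{v^3}3-\frac{v_x^2}8\Big),\qquad \int\Big(\frac{v^4}{12}-\frac{vv_x^2}8\Big).
\]
The first one rescales $x$. The second corresponds to the nonlocal term in Kodama's normal form \cite{Kod}.
\end{Ex}

\subsection{Infinitesimal deformations of KdV}
A \emph{cocycle} is a family $\theta$ of some shift $s\in\mathbb Z$ such that
\[
\{\theta_\qa,K_\qb\}=\{\theta_\qb,K_\qa\},\qquad \qa,\qb\in I.
\]
It is \emph{trivial} if $\theta_\qa=\{K_\qa,X\}+Z_\qa$ with $X$ of weight $s+3$ and $Z_\qa\in\cK$. By \eqref{coc}, $\Theta_\psi(K)$ is a cocycle for every array $\psi$ of shift $s$.

In this subsection $N=1$, $R=\C$ and $c\neq0$. We write $\theta^{mn}$ for the cocycle of the pair $0\leq m<n$. Its shift is $2m+2n-4$.

\begin{Lem}\label{upper}
The space of cocycles of shift $s$ modulo trivial ones is zero if $s$ is odd or negative. For $s=2r\geq0$ its dimension is at most $1+\lceil r/2\rceil$.
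\end{Lem}
\begin{proof}
Replace $v^{(n_1)}\cdots v^{(n_p)}$ by the symmetrization of $k_1^{n_1}\cdots k_p^{n_p}$. This identifies functionals of polynomial degree $p$ with symmetric polynomials modulo $k_1+\dots+k_p$, that is, with $\C[\pi_2,\dots,\pi_p]$, where $\pi_n=\sum k_j^n$. The bracket with $\int(v^{(n)})^2$ is the multiplication by $\pm2\pi_{2n+1}$.

The multiplication by $\pi_3$ is injective for $p\geq3$. The part of $K_n$ of lowest polynomial degree commutes with $\int v_x^2$, so for $n\geq2$ it is a non-zero multiple of $\int(v^{(n-2)})^2$. Subtracting elements of $\cK$, we may therefore assume that $\theta_3$ and $\theta_4$ have only terms of polynomial degree at least $3$.

Suppose that $\theta_3$ has only terms of degree at least $p\geq3$, and let $f$ be its part of degree $p$. If $\pi_3$ divides $f$, we remove $f$ by subtracting a cocycle $\{K,X\}$ with $X$ of degree $p$. This always happens for $p\geq5$. Indeed, $\{\theta_3,K_4\}=\{\theta_4,K_3\}$ forces $\theta_4$ to have only terms of degree at least $p$. Its part of degree $p$ then shows that $\pi_3$ divides $\pi_5f$, and $\pi_3,\pi_5$ are independent variables.

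The degree of $\theta_3$ is bounded by its weight, and a cocycle with $\theta_3=0$ is trivial by Lemma~\ref{cent}. So the only contributions come from $f$ modulo $\pi_3$ for $p=3$ and $p=4$. These lie in the part of $\C[\pi_2]$ of degree $s$ and in the part of $\C[\pi_2,\pi_4]$ of degree $s-2$. Counting monomials proves the lemma.
\end{proof}

\begin{Lem}\label{lower}
The cocycles $\theta^{mn}$ with $m+n=r+2\geq2$ form a basis of the cocycles of shift $2r$ modulo trivial ones.
\end{Lem}
\begin{proof}
There are $1+\lceil r/2\rceil$ of them, so it suffices to prove their independence. Rescaling $x$, we may assume that $c=-1/24$. The flow of $K_3$ is then $v_t=vv_x+v_{xxx}/12$.

We recall some classical facts \cite{ZF,GGKM}. The value of $K_n$ on the soliton $\kappa^2\operatorname{sech}^2\kappa x$ is $I_n(\kappa)=a_n\kappa^{2n-1}$, with $a_n\neq0$. For $\kappa_1>\kappa_2>0$ there is a rapidly decreasing solution which splits, as $t\to\pm\infty$, into two such solitons centred at $-\kappa_j^2t/3+x_j^\pm$. The error is exponentially small together with its derivatives, and
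\[
x_1^+-x_1^-=-\frac{\Lambda}{\kappa_1},\qquad x_2^+-x_2^-=\frac{\Lambda}{\kappa_2},\qquad \Lambda=\log\frac{\kappa_1+\kappa_2}{\kappa_1-\kappa_2}.
\]
Evaluate on this solution the quantities
\[
Y^{0n}=-\int_{\mathbb R}x\,h_n\,dx,\qquad Y^{mn}=\iint_{y<x}h_m(x)h_n(y)\,dx\,dy\quad(m\geq1).
\]
Since $\qp_th_n=\qp_xJ_{n3}$, integration by parts gives $dY^{mn}/dt=\theta_3^{mn}$.

As $t\to\pm\infty$, each $Y^{mn}$ is asymptotic to an affine function of $t$. Let us call the difference of the two constant terms its \emph{jump}. The solitons exchange their order and are displaced, so the jumps of $Y^{0n}$ and of $Y^{mn}$, $m\geq1$, are
\[
a_n\big(\kappa_1^{2n-2}-\kappa_2^{2n-2}\big)\Lambda,\qquad I_m(\kappa_2)I_n(\kappa_1)-I_m(\kappa_1)I_n(\kappa_2).
\]
These functions of $\kappa_1,\kappa_2$ are linearly independent, because $n\geq2$ and $\Lambda$ is not rational.

Suppose that $\sum\psi^{mn}\theta_3^{mn}=\{K_3,X\}+Z$ with $Z\in\cK$. Then $\sum\psi^{mn}Y^{mn}+X$ has constant time derivative $Z$, so its jump is zero. The local functional $X$ has the same limit at $t=\pm\infty$. Hence all $\psi^{mn}$ vanish.
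\end{proof}

\subsection{Infinitesimal deformations in any rank}
We return to arbitrary $N$, $R$ and $c$. A pair $\qa<\qb$ is \emph{diagonal of colour $i$} if $\qb$ has colour $i$ and $\qa$ is either $0$ or of colour $i$. Otherwise it is \emph{off-diagonal}. A pair with $|\qa|+|\qb|\geq4$ is \emph{admissible} if it is off-diagonal, or diagonal of a colour with $c_i\neq0$.

Let $\Pi$ be the operator on families which deletes, for each $i$ with $c_i=0$, the components in $\cF_{\{i\}}$ of the entries with indices $(i,n)$. If no $c_i$ vanishes, then $\Pi$ is the identity.

\begin{Prop}\label{H1}
Let $\theta$ be a cocycle with $\Pi\theta=\theta$. There is a unique array $\psi$ of the same shift, supported on admissible pairs, such that $\theta-\Theta_\psi(K)$ is trivial.
\end{Prop}
\begin{proof}
Let first $R=\C$. The cocycle condition and the notion of triviality split according to the components $\cF_S$. An off-diagonal pair of colours $i,j$ contributes only to $S=\{i,j\}$, and a diagonal pair of colour $i$ only to $S=\{i\}$. So we may assume that all entries of $\theta$ lie in one $\cF_S$. The case $S=\emptyset$ is trivial.

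Let $S=\{i\}$. If $\qa$ is not of colour $i$, then $\{\theta_\qa,K_{i,3}\}=0$, so $\theta_\qa\in\cK$. The other entries vanish if $c_i=0$. If $c_i\neq0$, they are described by Lemmas~\ref{upper} and~\ref{lower}.

Let $|S|\geq2$, and take $i<j$ in $S$. By (V3), the cocycle condition contains the relations
\begin{equation}\label{mix}
\qp_i\theta_\qb=\{\theta_{i,2},K_\qb\}.
\end{equation}
The operator $\qp_i$ is injective by \eqref{free}, so $\theta$ is determined by $\theta_{i,2}$. As $\{K_{i,2},X\}=-\qp_iX$, the cocycle is trivial if and only if $\theta_{i,2}\in\qp_i\cF_S$.

If $|S|\geq3$, then $\qp_i$ and $\qp_j$ are coprime in the ring \eqref{free}. The relation $\qp_i\theta_{j,2}=\qp_j\theta_{i,2}$ shows that $\theta$ is trivial. If $S=\{i,j\}$, then
\[
\cF_S/\qp_i\cF_S=\cF_{\{i\}}\otimes\cF_{\{j\}}.
\]
By \eqref{mix}, the class of $\theta_{i,2}$ in this space is killed by the brackets with $K_{i,3}$ and $K_{j,3}$. By Lemma~\ref{cent}, it is a unique linear combination of the $K_{i,m}\otimes K_{j,n}$. For the pair $\qa=(i,m)$, $\qb=(j,n)$, the entry of $\Theta(K)$ with index $(i,2)$ is $-\int h_\qa h_\qb$, whose class is $-K_\qa\otimes K_\qb$. This proves the classical case. Note that the families $\Theta_\psi(K)$, $\{K,X\}$ and $Z$ obtained in this way are all fixed by $\Pi$.

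Now let $R=\C[[\hbar]]$. Decompose $\theta$ modulo $\hbar$, and subtract the quantum cocycles defined by the same $\psi$, the same $X$ and the same coefficients of $Z$. The result is divisible by $\hbar$, and the quotient is again a cocycle fixed by $\Pi$. Iterating gives existence.

For uniqueness, suppose that $\Theta_\psi(K)=\{K,X\}+Z$. By the classical case, $\psi\equiv0$ modulo $\hbar$. A non-zero element of $\cK$ has a term without derivatives, while a bracket has none. So $Z\equiv0$ and $\{K,X\}\equiv0$ modulo $\hbar$. By Lemma~\ref{cent} we can subtract from $X$ an element of $\cK$ to make it divisible by $\hbar$. Dividing by $\hbar$ and iterating, we get $\psi=0$.
\end{proof}

\section{Classification and quantization}\label{S4}

\subsection{Reduction to rank one}\label{Sred}
Let $\cH$ be a hierarchy. We look for a frame $H$ of $\cH$, a canonical transformation $g$ and a kernel $\phi$ such that the frame
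\[
M=\Fl_{-\phi}(gH)
\]
satisfies $\Pi(M-K)=0$. This condition says that $M_0=K_0$, that $M_{i,n}$ involves only the colour $i$, and that $M_{i,n}=K_{i,n}$ when $c_i\neq0$.

Start with any $H$, $g$ and $\phi$. Suppose that $\Pi(M-K)=O(s)$ for some $s\geq1$, and let $\theta$ be its part of shift $s$. Then
\[
M=L+\theta+O(s+1),\qquad L=M-\Pi(M-K).
\]
The bracket $\{L_\qa,L_\qb\}$ vanishes unless $\qa$ and $\qb$ have the same colour $i$ with $c_i=0$. In that case it lies in the component $\cF_{\{i\}}$, where $\{\theta_\qa,K_\qb\}-\{\theta_\qb,K_\qa\}$ has no terms. So $\{M_\qa,M_\qb\}=0$ implies that $\theta$ is a cocycle. By Proposition~\ref{H1},
\[
\theta_\qa=\Theta_\psi(K)_\qa+\{K_\qa,X\}+\sum_\qb z_\qa^\qb K_\qb .
\]
Replace $\phi$ by $\phi+\psi$, replace $g$ by $\exp\{\cdot,-X\}\circ g$, and replace $H_\qa$ by $H_\qa-\sum z_\qa^\qb H_\qb$. By \eqref{lin}, this changes $M$ by $-\theta+O(s+1)$. Thus $\Pi(M-K)$ becomes $O(s+1)$. All corrections have shift at least $s$, so the process converges.

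\begin{proof}[Proof of Theorem~\ref{E}]
In the limit, $g\cH$ is spanned by $\Fl_\phi M$. Let $\cL_i$ be spanned by $\int1$ and the $M_{i,n}$. This proves the first assertion.

Let $\cH$ be classical. If every $\cL_i$ has a quantization, then $M$ lifts to a quantum frame $\hat M$ in which each entry involves only its own colour. Lift $g$ and $\phi$ by the same formulas. Then $g^{-1}\Fl_\phi\hat M$ spans a quantization of $\cH$.

Conversely, let $\hat\cH$ be a quantization of $\cH$. It has a frame lifting $H$. Run the process for $\hat\cH$, starting from this frame and from the same $g$ and $\phi$. At each step $\theta$ is divisible by $\hbar$. Applying Proposition~\ref{H1} to $\theta/\hbar$, we can take all corrections divisible by $\hbar$. So the resulting quantum hierarchies of rank one reduce to the $\cL_i$.
\end{proof}

\subsection{Non-vanishing dispersion}
\begin{proof}[Proof of Theorem~\ref{C}]
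If no $c_i$ vanishes, Sect.\,\ref{Sred} gives $M=K$. This proves that $\phi$ exists. The statement on the classical limit follows from Proposition~\ref{Pflow}(3).

For uniqueness, put $H=\Fl_\phi K$ and $H'=\Fl_{\phi'}K$, and suppose that $g=\exp\{\cdot,X\}$ maps the span of $H$ to the span of $H'$. We show by induction on $s$ that $\phi'-\phi=O(s)$ and that $X$ can be chosen of weight at least $s+3$. This holds for $s=1$.

Let $\psi$ be the part of $\phi'-\phi$ of shift $s$, and $X_0$ the part of $X$ of weight $s+3$. By \eqref{lin},
\[
H'-gH=\Theta_\psi(K)-\{K,X_0\}+O(s+1).
\]
The entries on the left belong to a hierarchy, so the entries of $\Theta_\psi(K)-\{K,X_0\}$ lie in $\cK$. Proposition~\ref{H1} gives $\psi=0$. Then $\{K_\qa,X_0\}\in\cK$, and this bracket vanishes because all its terms contain derivatives. Hence $X_0\in\cK$. Choose $Y$ in the span of $H$ such that $Y-X_0$ has higher weight. Replacing $g$ by $g\circ\exp\{\cdot,-Y\}$ completes the induction step.
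\end{proof}

\subsection{Dispersionless hierarchies}
Let $K^0$ be the classical frame $K$ with $c=0$, so that $K^0_{i,n}=\int v_i^n/n!$.

\begin{Prop}\label{hydro}
Fix the diagonal entries of a classical kernel $\phi$. Every dispersionless hierarchy $\cH_0$ is spanned by $\Fl_\phi K^0$ for exactly one choice of the off-diagonal entries.
\end{Prop}
\begin{proof}
Suppose that a frame $H$ of $\cH_0$ satisfies $H-\Fl_\phi K^0=O(s)$. The part $\theta$ of shift $s$ of this difference is a cocycle without derivatives. Its components of one colour lie in $\cK$. Apply Proposition~\ref{H1} to the rest, and keep only the terms without derivatives. We obtain
\[
\theta_\qa=\Theta_\psi(K^0)_\qa+\sum_\qb z^\qb_\qa K^0_\qb,
\]
with $\psi$ off-diagonal. Replacing $\phi$ by $\phi+\psi$ and $H_\qa$ by $H_\qa-\sum z_\qa^\qb H_\qb$ makes the difference $O(s+1)$. This proves existence.

If two choices give the same hierarchy, let $\psi$ be the part of lowest shift of their difference. By \eqref{lin}, the entries of $\Theta_\psi(K^0)$ lie in $\cK$. Hence $\psi=0$ by Proposition~\ref{H1}.
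\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
If no $c_i$ vanishes, all $\cL_i$ in Theorem~\ref{E} are KdV hierarchies, and these have quantizations. If $\cH$ is dispersionless, it is spanned by some $\Fl_\phi K^0$. Apply the same $\Fl_\phi$ to the quantum frame $K$ with $c=0$. By Proposition~\ref{Pflow}, the result spans a quantization of $\cH$ with the stated homogeneity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Canonical transformations do not change the dispersionless limit, and the limit of $\Fl_\phi K$ is $\Fl_\phi K^0$. By Theorem~\ref{C} and Proposition~\ref{hydro}, the classes with limit $\cH_0$ are in bijection with the diagonal entries of $\phi$. Those of colour $i$ are the coefficients of $x^my^n-x^ny^m$ in $\phi_i$, where $0\leq m<n$ and $m+n\geq3$.
\end{proof}

\section{The Camassa--Holm hierarchy}\label{S5}

In this section $N=1$. Put $w(k)=1-k^2$ and $m=w(\qp)u$. The Hamiltonians of the Camassa--Holm hierarchy \cite{CH} are homogeneous of degree $n$ in $u$, and are defined by
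\begin{equation}\label{len}
H_2=\frac12\int mu,\qquad (\qp-\qp^3)\vard{H_{n+1}}{m}=(2m\qp+m_x)\vard{H_n}{m}.
\end{equation}
In the variable $v=w(\qp)^{1/2}u$, the Hamiltonian operator $\qp-\qp^3$ becomes $\qp$, and $\bar H_n=(2n-3)!!\int v^n/n!$. Together with $\int1$ and $\int v$, the $H_n$ span a hierarchy with $c=0$. Expanded instead at a constant $u\neq0$, it has $c\neq0$, and Theorem~\ref{A} applies.

\subsection{The first quantum correction}
We write a functional of degree $p$ as $\frac1{p!}\int f(k_1,\dots,k_p)\,u\cdots u$, where $k_j$ differentiates the $j$-th factor. The symmetric series $f$, restricted to $\sum k_j=0$, is its \emph{symbol}. By \eqref{len}, the symbol of $H_3$ is
\[
\mu(k_1,k_2)=3-k_1^2-k_1k_2-k_2^2,
\]
and the symbol $\nu$ of $H_4$ satisfies
\[
(k_1+k_2+k_3)\,\nu=\sum_{\rm cyc}(2k_1+2k_2+k_3)\,w(k_3)\,\frac{\mu(k_1,k_2)}{w(k_1+k_2)} .
\]
The identity $(a+b)\mu(a,b)=(2a+b)w(b)+(a+2b)w(a)$ turns this into
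\begin{equation}\label{nu}
\nu=\sum_{ab|cd}\frac{\mu(k_a,k_b)\,\mu(k_c,k_d)}{w(k_a+k_b)}-12+\sum_{j=1}^4k_j^2,
\end{equation}
where the first sum runs over the three pairings of $\{1,2,3,4\}$.

From now on $k_1+k_2+k_3=0$, and $\mu$ without arguments means $\mu(k_1,k_2)$. Put $\ell=k_1+k_2$ and $\rho=q(\ell-q)$. In the explicit formula for the quantum bracket \cite[Theorem 1.1]{Wang}, the coefficient of a double contraction is a beta integral:
\[
\int_0^\ell q^{a}(\ell-q)^{b}\,dq=\frac{a!\,b!}{(a+b+1)!}\,\ell^{a+b+1}.
\]
Each contraction acquires a factor $1/w$ when we pass from $v$ to $u$. So the coefficient of $\hbar$ in $\{H_3,H_4\}$ is a cubic functional whose symbol is a non-zero multiple of
\begin{equation}\label{an}
A=\sum_{\rm cyc}\int_0^\ell\frac{\rho\,\mu(q,\ell-q)\,\nu(-q,q-\ell,k_1,k_2)}{w(q)\,w(\ell-q)}\,dq .
\end{equation}
Let $\mathcal E$ be the space of series $\mu\cdot\big(\omega(k_1)+\omega(k_2)+\omega(k_3)\big)$ with $\omega\in\C[[k]]$.

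\begin{Lem}\label{anom}
We have $A\equiv-2\pi_3$ modulo $\mathcal E$.
\end{Lem}
\begin{proof}
Substitute \eqref{nu} into \eqref{an}. The pairing of $k_1$ with $k_2$ contributes an element of $\mathcal E$. The other two pairings contribute equally, by the substitution $q\mapsto\ell-q$. The polynomial part of $\nu$ equals $-6-2\rho-2\mu$, and the term $-2\mu$ again contributes to $\mathcal E$. Hence $A\equiv\sum_{\rm cyc}B(\ell)+C$, where
\begin{align*}
B(\ell)&=-2\int_0^\ell\frac{\rho(3+\rho)(3-\ell^2+\rho)}{w(q)\,w(\ell-q)}\,dq,\\
C&=-2\int_{z_1}^{z_3}q_1q_3\Psi\,dq-2\int_{z_3}^{z_2}q_3q_2\Psi\,dq-2\int_{z_2}^{z_1}q_2q_1\Psi\,dq.
\end{align*}
Here $(z_1,z_2,z_3)=(0,k_1,\ell)$, $q_j=q-z_j$, and
\[
\Psi=\frac{\mu(q_1,-q_2)\,\mu(q_2,-q_3)\,\mu(q_3,-q_1)}{w(q_1)\,w(q_2)\,w(q_3)}.
\]
For small generic $k_j$, we evaluate these integrals by partial fractions in $q$.

Since $w(q)w(\ell-q)=\rho^2+2\rho+1-\ell^2$, the polynomial part of the integrand of $B$ contributes
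\[
-2\int_0^\ell(\rho+4-\ell^2)\,dq=\frac53\ell^3-8\ell.
\]
At infinity $\Psi=1+\lambda q^{-2}+O(q^{-3})$ for some $\lambda$, so the polynomial part of $q_iq_j\Psi$ is $q_iq_j+\lambda$. The constant $\lambda$ cancels between the three integrals, and the rest contributes $\sum_{\rm cyc}\ell^3/3$. The total polynomial contribution is $2\sum_{\rm cyc}\ell^3=-2\pi_3$.

The simple poles contribute multiples of $\log(1\pm k_j)$. Our expression is symmetric and odd, so it suffices to find the coefficient of $\log(1-\ell)=\log(1+k_3)$. We use $\mu(1,b)=(1-b)(2+b)$. In $B(\ell)$, the poles $q=1$ and $q=\ell-1$ together give
\[
-\frac{2w(\ell)(\ell+2)}{\ell}.
\]
In $C$, the pole $q_1=1$ at the endpoint $z_3$ gives
\[
-2\operatorname*{Res}_{q_1=1}q_3(q_1-q_2)\Psi=\frac{w(\ell)}{\ell}(1+k_1)(\mu-1+\ell+k_1).
\]
The pole $q_3=-1$ at the endpoint $z_1$ gives the same with $k_2$ in place of $k_1$. As $k_1^2+k_2^2=6-2\mu-\ell^2$, these two add up to $w(\ell)(\ell\mu+2\ell+4)/\ell$. The total coefficient is therefore $w(\ell)\mu$, and
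\[
\sum_{\rm cyc}B(\ell)+C=-2\pi_3+\mu\sum_{j=1}^3w(k_j)\log\frac{1+k_j}{1-k_j}.
\]
The last term lies in $\mathcal E$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}
Suppose that $H_3+\hbar F$ and $H_4+\hbar G$ commute modulo $\hbar^2$, and consider the cubic terms in the coefficient of $\hbar$. Only the linear part of $F$ and the quadratic part of $G$ can contribute. The former is central. The latter generates a flow $u_t=\omega(\qp)u$, so its bracket with $H_3$ has symbol in $\mathcal E$. Hence $A\in\mathcal E$, and Lemma~\ref{anom} gives
\[
\frac{\pi_3}{\mu}=\sum_{j=1}^3\omega(k_j)
\]
for some series $\omega$. In terms of the elementary symmetric functions, $\pi_3=3e_3$ and $\mu=3+e_2$. The part of degree $9$ on the left is $-e_2^3e_3/27$. On the right it is a multiple of $\pi_9=3e_3^3-9e_2^3e_3$. Since $e_2$ and $e_3$ are algebraically independent, this is impossible. The theorem is proved. \qed

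\section{Conclusion}\label{S6}

Theorem~\ref{C} is parallel to the Givental--Teleman classification \cite{Giv,Tel}, which builds every semisimple cohomological field theory from copies of the trivial one. Here the building block is the KdV hierarchy, and the kernel $\phi$ takes the place of the $R$-matrix. The class of hierarchies is much larger than in \cite{BR16,BlR}. A semisimple cohomological field theory leads to a metric of Egorov type, which depends on functions of one variable, whereas the off-diagonal entries of $\phi$ are arbitrary series in two variables. At the classical dispersionless level, Proposition~\ref{hydro} can be compared with Zakharov's dressing construction of orthogonal coordinate systems \cite{Zak}.

Three questions are not addressed here. First, by Theorems~\ref{B} and~\ref{E}, the obstructions to quantization are carried exactly by hierarchies of rank one with $c=0$, and we do not know which of these can be quantized. Second, we have not studied whether the quantum corrections converge in $v$ when the classical hierarchy is analytic. Third, the eigenvalue problem solved in \cite{Wang} for the dispersionless KdV hierarchy can now be posed for every hierarchy of Theorem~\ref{A}.

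\begin{thebibliography}{99}

\bibitem{ALM} A. Arsie, P. Lorenzoni, A. Moro, \emph{On integrable conservation laws}, Proc. R. Soc. A 471 (2015), 20140124.

\bibitem{BBL} T. Bargheer, N. Beisert, F. Loebbert, \emph{Long-range deformations for integrable spin chains}, J. Phys. A 42 (2009), 285205.

\bibitem{Blot} X. Blot, \emph{Equivalence of quantizations of the dispersionless KdV hierarchy}, arXiv:2510.10234.

\bibitem{BlR} X. Blot, P. Rossi, \emph{Meromorphic differentials, twisted DR cycles and quantum integrable hierarchies}, arXiv:2408.13806.

\bibitem{BR16} A. Buryak, P. Rossi, \emph{Double ramification cycles and quantum integrable systems}, Lett. Math. Phys. 106 (2016), 289--317.

\bibitem{BR25} A. Buryak, P. Rossi, \emph{Deformations of the Riemann hierarchy and the geometry of $\overline{\mathcal M}_{g,n}$}, preprint (2025).

\bibitem{CH} R. Camassa, D. Holm, \emph{An integrable shallow water equation with peaked solitons}, Phys. Rev. Lett. 71 (1993), 1661--1664.

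\bibitem{CPS} G. Carlet, H. Posthuma, S. Shadrin, \emph{Deformations of semisimple Poisson pencils of hydrodynamic type are unobstructed}, J. Differential Geom. 108 (2018), 63--89.

\bibitem{CNST} A. Cavagli\`a, S. Negro, I. Sz\'ecs\'enyi, R. Tateo, \emph{$T\bar T$-deformed 2D quantum field theories}, JHEP 10 (2016), 112.

\bibitem{Dub06} B. Dubrovin, \emph{On Hamiltonian perturbations of hyperbolic systems of conservation laws, II}, Comm. Math. Phys. 267 (2006), 117--139.

\bibitem{Dub09} B. Dubrovin, \emph{Hamiltonian perturbations of hyperbolic PDEs: from classification results to the properties of solutions}, in: New Trends in Mathematical Physics, Springer, 2009, 231--276.

\bibitem{DLYZ} B. Dubrovin, S.-Q. Liu, D. Yang, Y. Zhang, \emph{Hodge integrals and tau-symmetric integrable hierarchies of Hamiltonian evolutionary PDEs}, Adv. Math. 293 (2016), 382--435.

\bibitem{DLZ} B. Dubrovin, S.-Q. Liu, Y. Zhang, \emph{On Hamiltonian perturbations of hyperbolic systems of conservation laws, I}, Comm. Pure Appl. Math. 59 (2006), 559--615.

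\bibitem{FF} B. Feigin, E. Frenkel, \emph{Integrals of motion and quantum groups}, Lecture Notes in Math. 1620, Springer, 1996, 349--418.

\bibitem{GGKM} C. Gardner, J. Greene, M. Kruskal, R. Miura, \emph{Korteweg--de Vries equation and generalizations, VI}, Comm. Pure Appl. Math. 27 (1974), 97--133.

\bibitem{Get} E. Getzler, \emph{A Darboux theorem for Hamiltonian operators in the formal calculus of variations}, Duke Math. J. 111 (2002), 535--560.

\bibitem{Giv} A. Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001), 551--568.

\bibitem{Kod} Y. Kodama, \emph{Normal forms for weakly dispersive wave equations}, Phys. Lett. A 112 (1985), 193--196.

\bibitem{LZ} S.-Q. Liu, Y. Zhang, \emph{On quasi-triviality and integrability of a class of scalar evolutionary PDEs}, J. Geom. Phys. 57 (2006), 101--119.

\bibitem{SW} J. Sanders, J. P. Wang, \emph{On the integrability of homogeneous scalar evolution equations}, J. Differential Equations 147 (1998), 410--434.

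\bibitem{SZ} F. Smirnov, A. Zamolodchikov, \emph{On space of integrable quantum field theories}, Nucl. Phys. B 915 (2017), 363--383.

\bibitem{Tel} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012), 525--588.

\bibitem{Tsa} S. Tsarev, \emph{The geometry of Hamiltonian systems of hydrodynamic type. The generalized hodograph method}, Math. USSR-Izv. 37 (1991), 397--419.

\bibitem{Wang} Z. Wang, \emph{Quantum dispersionless KdV hierarchy revisited}, arXiv:2410.16747.

\bibitem{Yang} D. Yang, \emph{Hamiltonian perturbations at the second-order approximation}, Ann. Henri Poincar\'e 21 (2020), 3919--3937.

\bibitem{Zak} V. Zakharov, \emph{Description of the $n$-orthogonal curvilinear coordinate systems and Hamiltonian integrable systems of hydrodynamic type, I}, Duke Math. J. 94 (1998), 103--139.

\bibitem{ZF} V. Zakharov, L. Faddeev, \emph{Korteweg--de Vries equation: a completely integrable Hamiltonian system}, Funct. Anal. Appl. 5 (1971), 280--287.

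\bibitem{ZS} V. Zakharov, E. Schulman, \emph{On additional motion invariants of classical Hamiltonian wave systems}, Physica D 29 (1988), 283--320.

\end{thebibliography}

\end{document}
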